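\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,hyperref}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{coro}[subsubsection]{Corollary}
\newtheorem{defi}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\FL}{\mathcal{FL}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\WM}{{}^MW}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}
\DeclareMathOperator{\tr}{tr}

\title{A short route to higher Coleman theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

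\begin{document}

\begin{abstract}
We give a short proof of the main theorem of Boxer and Pilloni on the finite slope local cohomology of Shimura varieties: the spectral sequence, analytic continuation, duality and vanishing. Fujita's vanishing theorem takes the place of perfectoid Shimura varieties, so the Shimura datum need not be of abelian type. We also prove the slope bounds which they conjectured, and obtain their classicality theorem without eigenvarieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Coleman's theorem that overconvergent modular forms of small slope are classical \cite{Col} is a statement about $\HH^0$ of a modular curve. Boxer and Pilloni \cite{BP} found its counterpart in every degree of coherent cohomology, for Shimura varieties of abelian type. They attach local cohomology groups to the Bruhat cells of the Hodge--Tate flag variety. Their main theorem says that the finite slope parts of these groups behave like the terms of Kempf's Cousin complex \cite{Kem}.

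This paper gives a much shorter proof of that theorem, and of the slope bounds and the classicality theorem which accompany it. We take only definitions from \cite{BP}. The facts about Shimura varieties which we quote from elsewhere are listed in section \ref{ss-inputs}. We do not discuss $p$-adic families.

\subsection{Setup}
Let $(G,X)$ be a Shimura datum of any type, and $p$ a prime such that $G_{\qq_p}$ is quasi-split. Our conventions are those of \cite[\S1.1]{BP}. Thus $F/\qq_p$ is a finite extension which splits $G$ and receives the reflex field, $v(p)=1$, the torus and Borel subgroup $T\subset B$ are defined over $\qq_p$, and $P=MN\supset B$ is the parabolic subgroup of $G_F$ attached to the Hodge cocharacter $\mu$. We fix a reductive model of $G_F$ over $\ocal_F$ in which $T$ is a maximal torus. Let $\Phi^\pm$ be the positive and negative roots, $\Phi_N$ the roots of $N$, and $2\rho$, $2\rho_{nc}$ the sums of $\Phi^+$ and $\Phi_N$. Let $w_{0,M}$ be the longest element of $W_M$, and $\WM$ the set of shortest representatives of $W_M\backslash W$. The adic flag variety $\FL=P\backslash G$ has dimension $d$, and we identify $\WM$ with its set of $T$-fixed points. We put $\ell_+(w)=\ell(w)$ and $\ell_-(w)=d-\ell(w)$.

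Let $K=K^pK_p$ be a neat level, where $K_p$ is the group of elements of $G(\qq_p)\cap G(\ocal_F)$ which lie in $B$ modulo $p^m$ and in its unipotent radical modulo $p^b$, for some $m\geq\max(b,1)$. The theorems of \cite[\S1]{BP} concern $m=1$, $b=0$. Let $T^\pm$ be the monoid of $t\in T(\qq_p)$ with $v(\alpha(t))\geq0$ for all $\alpha\in\Phi^\pm$, and define $T^{\pm\pm}$ by strict inequalities. By the Iwahori decomposition of $K_p$, the operators $u_t=[K_ptK_p]$ satisfy $u_su_t=u_{st}$ for $s,t\in T^\pm$.

Let $\cS$ be the adic space over $F$ of a smooth projective toroidal compactification at level $K$, with boundary $D$. Let $\kappa$ be an $M$-dominant weight defining an automorphic vector bundle, and $\cV_\kappa$ the canonical extension of that bundle. On $\cS$, the letter $\cE$ stands for either $\cV_\kappa$ or $\cV_\kappa(-D)$. Its Serre dual $\cE^*=\cE^\vee\otimes\Omega^d$ is $\cV_{\kappa^\vee}(-D)$ or $\cV_{\kappa^\vee}$ respectively, where $\kappa^\vee=-2\rho_{nc}-w_{0,M}\kappa$.

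The Hodge--Tate period map induces a continuous map $\cS\to\FL/K_p$. We write $\cS(U)$ for the preimage of a $K_p$-stable set $U\subset\FL$. For $K_p$-stable open sets $U'\subset U$ we put
\[
\HH^i(U,U';\cE)=\HH^i_{\cS(U\setminus U')}(\cS(U),\cE),
\]
and we omit $U'$ when it is empty.

\subsection{Overconvergent cohomologies}
Call $I\subset\WM$ \emph{$+$-closed} if it is a lower set for the Bruhat order, and \emph{$-$-closed} if it is an upper set. In either case let $\tube{I}\subset\FL$ be the tube of the union of the cells $P\backslash PwB$, $w\in I$, of the special fibre. Given a sign, let $I_w$ be the smallest $\pm$-closed set containing $w$, and put
\[
\HH^i_w(\cE)^\pm=\HH^i(\tube{I_w},\tube{I_w\setminus\{w\}};\cE).
\]
The $u_t$, $t\in T^\pm$, and the Hecke operators away from $p$ act on these groups. Their finite slope parts are the groups $\HH^i_w(K^p,\kappa)^{\pm,fs}$ and $\HH^i_w(K^p,\kappa,cusp)^{\pm,fs}$ of \cite[\S5.4.1]{BP}. For data of abelian type, the following is \cite[Theorem 1.2.1]{BP}.

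\begin{thm}\label{thm-main}
The groups $\HH^i_w(\cE)^\pm$ have slope decompositions for $u_t$, $t\in T^{\pm\pm}$, and their finite slope parts have the following properties.
\begin{enumerate}
\item {\bf(Spectral sequence)} There is a Hecke equivariant spectral sequence
\[
\mathbf{E}_1^{a,b}=\bigoplus_{\ell_\pm(w)=a}\HH^{a+b}_w(\cE)^{\pm,fs}\Rightarrow\HH^{a+b}(\cS,\cE)^{\pm,fs}.
\]
\item {\bf(Analytic continuation)} The Igusa variety $\cS(wK_p)$ has arbitrarily small neighborhoods $\cS(U\setminus U')$ for which $\HH^i(U,U';\cE)^{fs}\cong\HH^i_w(\cE)^{\pm,fs}$, canonically and Hecke equivariantly. See section \ref{ss-fs} for the range of possible supports.
\item {\bf(Duality)} The spaces $\HH^i_w(\cE)^{\pm,fs}$ and $\HH^{d-i}_w(\cE^*)^{\mp,fs}$ are in perfect duality, with $u_t$ adjoint to $u_{t^{-1}}$. This is the first page of a duality between the spectral sequences of (1), which is Serre duality on the abutments.
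\item {\bf(Vanishing)} The group $\HH^i_w(\cV_\kappa(-D))^{\pm,fs}$ is zero for $i>\ell_\pm(w)$, and $\HH^i_w(\cV_\kappa)^{\pm,fs}$ is zero for $i<\ell_\pm(w)$. The image of the first in the second is therefore zero for $i\neq\ell_\pm(w)$.
\end{enumerate}
\end{thm}

As in \cite{BP}, the finite slope part is the limit over $h$ of the finite dimensional parts of slope $\leq h$, and a duality is perfect if it is so on each of these. We prove all statements for each $h$.

\subsection{Slope bounds and classicality}
Put
\[
\chi_w^+=w^{-1}w_{0,M}(\kappa+\rho)+\rho,\qquad\chi_w^-=w^{-1}(\kappa+\rho)-\rho.
\]

\begin{thm}[Slope bounds]\label{thm-slopes}
Every character $\lambda$ of $T^\pm$ occurring in $\HH^i_w(\cE)^{\pm,fs}$ satisfies $v(\lambda(t))\geq v(\chi_w^\pm(t))$ for all $t\in T^\pm$.
\end{thm}

Let $C(\kappa)^\pm$ be the set of $w\in\WM$ such that $\rho\mp\chi_w^\pm$ is dominant. It has a single element if $\kappa+\rho$ is regular. A character $\lambda$ of $T^\pm$ has \emph{small slope} if for each $w\notin C(\kappa)^\pm$ there is a $t\in T^\pm$ with $v(\lambda(t))<v(\chi_w^\pm(t))$. This is the condition $\pm,ss^M(\kappa)$ of \cite{BP}, and we abbreviate it to $ss$.

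\begin{coro}[Classicality and vanishing]\label{cor-class}
If $\kappa+\rho$ is regular and $C(\kappa)^\pm=\{w\}$, then $\HH^i_w(\cE)^{\pm,ss}\cong\HH^i(\cS,\cE)^{\pm,ss}$ for all $i$. For any $\kappa$, the group $\HH^i(\cS,\cV_\kappa(-D))^{\pm,ss}$ is zero for $i>\max\ell_\pm(C(\kappa)^\pm)$, and $\HH^i(\cS,\cV_\kappa)^{\pm,ss}$ is zero for $i<\min\ell_\pm(C(\kappa)^\pm)$.
\end{coro}

\begin{rem}
Theorem \ref{thm-slopes} is \cite[Conjecture 5.9.2]{BP}. It is proved there for interior cohomology, by deformation along an eigenvariety \cite[Theorem 1.3.1]{BP}. Siegel varieties were later treated by integral methods in \cite{BP2}. Corollary \ref{cor-class} contains the classicality theorem \cite[Theorem 1.3.2]{BP}, which in the non-compact case requires a more restrictive ``strongly small slope'' condition.
\end{rem}

\subsection{The method, and earlier work}
The groups $\HH^i_w$, the Bruhat filtration, and the use of compact operators and of duality for dagger affinoids all come from \cite{BP}. The proof is shortened in three places.

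First, vanishing is deduced in \cite{BP} from the affineness of the period map. This rests on Scholze's perfectoid Shimura varieties \cite{Sch3} and on a descent from Hodge type to abelian type \cite[\S\S4.4--4.5]{BP}. We need only acyclicity. As in \cite{Sch3,PS}, homogeneous coordinates on $\FL$ give sections modulo $p$ of a line bundle on a formal model. They generate it, so it is nef, and Fujita's theorem applies. This step was suggested by Witaszek's semiampleness theorem \cite{Wit}, which we do not use. For other recent approaches to general Shimura varieties, see the vanishing theorems of Lan and Pan \cite{LP}, and the perfectoidness theorems of Nath \cite{Nath} and Partofard \cite{Par}, which rely on good integral models.

Second, the explicit support conditions of \cite[\S\S3, 5.2--5.4]{BP} are replaced by one soft notion, that of a trap. The model here is Conley's theory of attractors \cite{Con}, in which an index is defined up to shift equivalence \cite{FR}. The same mechanism underlies Buzzard's analytic continuation \cite{Buz}. Since all traps of a given type have the same finite slope cohomology, each argument can use the most convenient ones.

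Third, we bound slopes directly, using the Faltings extension as computed by Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC}. The closest precedents are Howe's proof of classicality for modular curves through completed cohomology \cite{How}, and the use of coherent duality on integral models by Fakhruddin and Pilloni \cite{FP}. This step is not needed for theorem \ref{thm-main}.

\section{Cohomological preliminaries}

We use two facts about the topology of proper adic spaces. The closure of a quasi-compact open set consists of the specializations of its points, so disjoint quasi-compact open sets have disjoint closures. By compactness of the constructible topology, an open set which contains the intersection of a decreasing family of quasi-compact open sets contains one of them.

\subsection{Slope decompositions}
Let $u$ be an endomorphism of an $F$-vector space $V$, and $\mathcal{Q}_h$ the set of monic polynomials whose roots have valuation $\leq h$. We say that $V$ \emph{has slope decompositions} if for each $h\in\qq$ there is a $u$-stable decomposition $V=V^{\leq h}\oplus V^{>h}$, where $V^{\leq h}$ is finite dimensional and killed by some $Q(u)$, $Q\in\mathcal{Q}_h$, and every such $Q(u)$ is invertible on $V^{>h}$.

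Between $F[u]$-modules of these two kinds, $\mathrm{Hom}$ and $\mathrm{Ext}^1$ vanish in both directions. Hence the decompositions are unique, they pass to kernels, cokernels and extensions, and $V\mapsto V^{\leq h}$ is exact. They exist for $u$ if they exist for a power of $u$. For a compact operator on a Banach space they exist and have continuous projectors \cite{Ser}.

\begin{lem}\label{lem-shift}
Let $f:V\to V_1$ be a map of $F[u]$-modules, and suppose that $gf=u^n$ and $fg=u^n$ for some linear map $g:V_1\to V$. If one of $V$, $V_1$ has slope decompositions then so has the other, and $f:V^{\leq h}\to V_1^{\leq h}$ is bijective.
\end{lem}
\begin{proof}
The kernel and cokernel of $f$ are killed by $u^n$. So they have slope decompositions, with zero part of slope $\leq h$.
\end{proof}

\subsection{Compact maps}\label{ss-cech}
Let $\cX$ be proper over $F$, with a coherent sheaf. The relative cohomology of a pair $O'\subset O$ of quasi-compact open sets is computed by a bounded \v{C}ech complex $\check C(O,O')$ of Banach spaces. As $F$ is discretely valued, closed subspaces have closed complements, so a continuous quasi-isomorphism of such complexes is a homotopy equivalence. Thus the choice of affinoid covering is immaterial, and pullback and trace maps are represented by continuous chain maps.

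Let $O_1'\subset O_1$ be another such pair, with $\overline{O_1}\subset O$ and $\overline{O_1'}\subset O'$. Cover $\overline{O_1}$ by finitely many affinoids $O_a\Subset\widetilde O_a\subset O$, in such a way that some of them cover $\overline{O_1'}$ and have $\widetilde O_a\subset O'$. Restriction from $(O,O')$ to $(O_1,O_1')$ factors through restriction from $\{\widetilde O_a\}$ to $\{O_a\}$. As in \cite{Kie}, it is therefore represented by a compact chain map.

\subsection{Duality}
Suppose that $\cX$ is also smooth of dimension $d$, and let $\cE$ be any vector bundle. For an affinoid open set $O$, Serre duality for dagger affinoids says the following (\cite[Theorem 4.4]{GK}, with \cite{Bey} for the trace). The groups $\HH^i(\overline O,\cE)$ and $\HH^{d-i}_{\overline O}(\cX,\cE^*)$ vanish for $i\neq0$. For $i=0$, cup product followed by $\tr:\HH^d(\cX,\Omega^d)\to F$ identifies the second with the continuous dual of the first, which is the space of overconvergent sections.

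\begin{lem}\label{lem-dual}
Let $O\subset\cX$ be quasi-compact and open, and let $\varphi$ be a linear form on $\HH^i(O,\cE)$ induced by a continuous chain map $\check C(O)\to F[-i]$. There is a class $y\in\HH^{d-i}_{\overline O}(\cX,\cE^*)$ with $\tr(x\cup y)=\varphi(x|_O)$ for all $x\in\HH^i(\overline O,\cE)$.
\end{lem}
\begin{proof}
Cover $O$ by finitely many affinoids $O_a$. The Mayer--Vietoris spectral sequences of the closed covering $\{\overline{O_a}\}$, for $\HH^\bullet(\overline O,\cE)$ and for $\HH^\bullet_{\overline O}(\cX,\cE^*)$, are paired by cup product, and each has a single row. These rows are the overconvergent \v{C}ech complex and its continuous dual. The restriction of $\varphi$ to overconvergent cochains is a cycle of the dual complex, and we let $y$ be its class.
\end{proof}

\subsection{An acyclicity criterion}
We recall Fujita's theorem \cite{Fuj}. Let $\mathcal{A}$ be an ample line bundle and $\mathcal{F}$ a coherent sheaf on a projective scheme over any field. Then there is an integer $c$ such that $\mathcal{F}\otimes\mathcal{A}^c\otimes\mathcal{N}$ has no higher cohomology for every nef line bundle $\mathcal{N}$.

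\begin{lem}\label{lem-fujita}
Let $\cX$ be a projective variety over a finite extension of $\qq_p$, with an ample line bundle $\mathcal{L}$ and a finite affinoid covering $\{O_a\}$. Let $s_{a,0},\dots,s_{a,n}$ generate $\mathcal{L}$ on $O_a$, and suppose that
\[
|s_{a,j}-s_{b,j}|\leq|p|\max_l|s_{a,l}|\quad\text{on }O_a\cap O_b.
\]
Let $O$ be the open set defined on $O_a$ by $|s_{a,j}|\leq|s_{a,0}|$ for all $j$. Then $\HH^i(O,\mathcal{F})=0$ for all $i>0$ and all coherent sheaves $\mathcal{F}$ on $\cX$.
\end{lem}
\begin{proof}
Refine the covering so that on each $O_a$ one of the $s_{a,j}$, say $e_a$, dominates the others. Embed $\cX$ in projective space by a power of $\mathcal{L}$, and take the resulting formal model. By Raynaud's theory \cite{BL}, it has an admissible blow-up $\mathfrak{X}$ on which the $O_a$ come from open sets, and on which the power bounded functions $s_{b,j}/e_a$ and $(s_{a,j}-s_{b,j})/pe_a$ are regular over their domains. The $e_a$ are then local generators of a model $\mathfrak{L}$ of $\mathcal{L}$. The $s_{a,j}$ glue to global sections $\bar s_j$ which generate $\mathfrak{L}$ on the special fibre $\mathfrak{X}_0$. So $\mathfrak{L}$ is nef on $\mathfrak{X}_0$, and $O$ is the tube of $\mathfrak{U}=\{\bar s_0\neq0\}$.

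Being a blow-up of a projective model, $\mathfrak{X}$ carries a model $\mathfrak{A}$ of some power $\mathcal{L}^k$ which is ample on $\mathfrak{X}_0$. Take a $p$-torsion free coherent model of $\mathcal{F}$ and twist it by $(\mathfrak{A}\otimes\mathfrak{L}^{-k})^c$. The result $\mathfrak{F}$ is again a model of $\mathcal{F}$; let $\mathfrak{F}_0$ be its reduction. For suitable $c$, Fujita's theorem gives $\HH^i(\mathfrak{X}_0,\mathfrak{F}_0\otimes\mathfrak{L}^r)=0$ for all $i>0$ and $r\geq kc$. Taking the colimit along multiplication by $\bar s_0$ gives $\HH^i(\mathfrak{U},\mathfrak{F}_0)=0$. The \v{C}ech complex of $\mathfrak{F}$ on $\mathfrak{U}$ is complete and torsion free, and it is exact in positive degrees modulo a uniformizer. It is therefore exact in positive degrees, and we invert $p$.
\end{proof}

\section{Flag variety}

\subsection{Dynamics}
Let $B^+=B$, let $B^-$ be the opposite Borel subgroup, and put $C_w^\pm=P\backslash PwB^\pm$. If $I$ is $\pm$-closed then $X_I^\pm=\bigcup_{w\in I}C_w^\pm$ is closed, and the complement $I^c$ is $\mp$-closed. The intersection $C_w^+\cap C_{w'}^-$ is empty unless $w'\leq w$, and is $\{w\}$ if $w'=w$. In particular $X_I^\pm$ and $X_{I^c}^\mp$ are disjoint. All this holds over $\ocal_F$.

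For $r\in\qq_{>0}$, let $\cG_r$ be the affinoid group of elements congruent to $1$ modulo $p^r$, and put $X_I^\pm(r)=X_I^\pm\cG_r\subset\FL$. As the action map $X_I^\pm\times G\to\FL$ is flat, these sets are quasi-compact and open. Their intersection is $X_I^\pm$. They are stable under $B^\pm(\ocal_F)$. They are also stable under $T^\pm$, because $X_I^\pm(r)=X_I^\pm(\cG_r\cap B^\mp)$ and $t^{-1}(\cG_r\cap B^\mp)t\subset\cG_r$ for $t\in T^\pm$.

\begin{lem}\label{lem-attract}
Let $I$ be $\pm$-closed and $t\in T^{\pm\pm}$. Let $Z\subset\FL$ be closed and disjoint from $X_{I^c}^\mp$, and let $U$ be an open set containing $X_I^\pm$. Then $Zt^n\subset U$ for $n\gg0$.
\end{lem}
\begin{proof}
We may assume that $U=X_I^\pm(r)$. A point $x\in Z$ has the form $wg$, with $w\in I$ and $g$ in the unipotent radical of $B^\mp$. Thus $xt^n=wt^{-n}gt^n$ lies in $w\cG_r\subset U$ for $n\gg0$. The open sets $Ut^{-n}$ increase and cover $Z$, which is quasi-compact.
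\end{proof}

\subsection{Traps}
\begin{defi}
Let $I$ be $\pm$-closed. A $\pm$-trap of type $I$ is an open set $U\subset\FL$, stable under $K_p$ and $T^\pm$, which contains $X_I^\pm$ and whose closure does not meet $X_{I^c}^\mp$.
\end{defi}

The intersection of $\pm$-traps of types $I$ and $J$ is a $\pm$-trap of type $I\cap J$. If $U$ is a $\pm$-trap of type $I$, then $\FL\setminus\overline U$ is a $\mp$-trap of type $I^c$.

\begin{lem}\label{lem-tubes}
If $I$ is $\pm$-closed, then $\tube{I}$ is a $\pm$-trap of type $I$.
\end{lem}
\begin{proof}
Let $I$ be $+$-closed; we treat $I$ and $I^c$ together. The tube $\tube{I^c}$ is the quasi-compact set of points which specialize outside $X_I^+$, and $\tube{I}$ is the complement of its closure. These are disjoint $K_p$-stable open sets, containing $X_{I^c}^-$ and $X_I^+$ respectively. Points of the special fibre of a cell lift to that cell, so $\tube{I}=\bigcup_{r>0}X_I^+(r)$. This is $T^+$-stable. Hence the closure of $\tube{I^c}$ is $T^-$-stable. So is $\tube{I^c}$ itself, since inclusions of quasi-compact open sets can be tested on classical points.
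\end{proof}

We shall use the following $\pm$-traps of type $I$, all of which increase with $I$:
\[
A_I^+=X_I^+(1),\qquad A_I^-=\tube{I},\qquad U_I^\pm=\FL\setminus\overline{A_{I^c}^\mp}.
\]
Here $A_I^+$ is $K_p$-stable because $K_p\subset B(\ocal_F)\cG_1$, and it lies in $\tube{I}$. The sets $A_I^\pm$ and $A_{I^c}^\mp$ are quasi-compact and disjoint, so
\begin{equation}\label{eq-cover}
\overline{A_I^\pm}\subset U_I^\pm,\qquad U_I^\pm\cup U_{I^c}^\mp=\FL.
\end{equation}

\begin{lem}\label{lem-small}
For $w\in\WM$ and $s>0$, there are quasi-compact $\pm$-traps $A'\subset A$, of types $I_w\setminus\{w\}$ and $I_w$, with $A\setminus A'\subset w\cG_sK_p$.
\end{lem}
\begin{proof}
Put $I=I_w$, $I'=I\setminus\{w\}$ and $J=(I')^c$. As $X_I^\pm\cap X_J^\mp=\{w\}$, we can choose $r$ such that $E=X_I^\pm(r)$ and $E'=X_J^\mp(r)$ meet inside $w\cG_s$. We claim that
\[
EK_p\cap E'K_p=(E\cap E')K_p.
\]
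Indeed, given $k_1,k_2\in K_p$, write $k_1k_2^{-1}=gg'$ with $g\in K_p\cap B^\pm$ and $g'\in K_p\cap B^\mp$. Then $k=g^{-1}k_1=g'k_2$ satisfies $Ek_1=Ek$ and $E'k_2=E'k$.

Now take $t\in T^{\pm\pm}$ and put
\[
A=A_I^\pm t^nK_p,\qquad A'=A\cap\bigcap_{\gamma\in K_pt^nK_p/K_p}A_{I'}^\pm\gamma^{-1}.
\]
These are quasi-compact traps of the required types; they are $T^\pm$-stable because the double cosets of elements of $T^\pm$ commute. For $n\gg0$, lemma \ref{lem-attract} gives $A\subset EK_p$. With the opposite sign, it gives $A\setminus A'\subset(\FL\setminus A_{I'}^\pm)t^{-n}K_p\subset E'K_p$.
\end{proof}

\section{Shimura varieties}

\subsection{Recollections}\label{ss-inputs}
Let $\cS^*$ be the minimal compactification. Subscripts indicate a change of level. The following facts hold for every Shimura datum.

\smallskip\noindent\textbf{(S1)} Let $K''\subset K'$ be a normal inclusion of levels, and $g:\cS_{K''}\to\cS_{K'}$ the map given by compatible cone decompositions. Then $\mathrm{R}^ig_*\cE=0$ for $i>0$, and $(g_*\cE)^{K'/K''}=\cE$ \cite[\S2]{Har}.

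\smallskip\noindent\textbf{(S2)} The map $f:\cS\to\cS^*$ is proper and birational with normal target, so its geometric fibres are connected. The bundle $\omega=\Omega^d(D)=\cV_{-2\rho_{nc}}$ descends to an ample bundle on $\cS^*$ \cite[Proposition 3.4]{Mum}. We have $\mathrm{R}^if_*\cV_\kappa(-D)=0$ for $i>0$ \cite[\S4.2]{Lan}.

\smallskip\noindent\textbf{(S3)} Let $\cS_\infty$ be the diamond $\varprojlim_{K_p'}\cS_{K^pK_p',\Cp}$, for a fixed cone decomposition. There is a Galois invariant period map $\pi:\cS_\infty\to\FL$. It is compatible with changes of tame level and cone decomposition, and with the right action of $G(\mathbb{A}_f)$, which acts on $\FL$ through $G(\qq_p)$. For a representation $V$ of $P$, let $\underline V$ be the bundle on $\FL$ of functions $\phi:G\to V$ with $\phi(qg)=q\phi(g)$ for $q\in P$. If $V_\kappa$ is the representation of $M$ of highest weight $\kappa$, then $\pi^*\underline{V_\kappa}$ is equivariantly isomorphic to the pullback of $\cV_\kappa$. (We trivialize Tate twists.) This goes back to \cite{Sch3,CS}. In general it follows from the Riemann--Hilbert correspondence \cite[Theorem 5.3.1]{DLLZ}, as was observed in \cite{BP}; see \cite[\S4]{RC}.

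\smallskip\noindent\textbf{(S4)} This last fact is used only for theorem \ref{thm-slopes}. On a smooth rigid space over $\Cp$, the higher direct images of $\widehat\ocal$ from the pro-\'etale to the \'etale site form the algebra $\bigwedge^\bullet\Omega^1$, with $dz/z$ corresponding to the Kummer class of $z$ \cite[\S3]{Sch2}. On the open Shimura variety, the automorphic bundle attached to $\mathfrak{n}=\mathrm{Lie}\,N$ is the tangent bundle $\mathcal{T}$. The extension
\begin{equation}\label{eq-ext}
0\to\mathfrak{n}\to\mathfrak{n}\oplus F\,d\mu\to F\to0
\end{equation}
of $P$-modules, whose middle term lies in $\mathrm{Lie}\,P$, pulls back along $\pi$ and descends to a class $\xi\in\HH^1_{\text{pro\'et}}(\mathcal{T}\otimes\widehat\ocal)$. This pullback is the dual of the Faltings extension \cite[\S5]{RC}. In other words, the image of $\xi$ in $\HH^0(\mathcal{T}\otimes\Omega^1)$ is the identity of $\mathcal{T}$, up to sign.

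\subsection{Action of the Hecke algebra}\label{ss-hecke}
Let $U'\subset U$ be open subsets of $\FL$ stable under some open subgroup of $G(\qq_p)$, as quasi-compact open sets always are. Let $\bH^i(U,U';\cE)$ be the colimit over all levels of the groups $\HH^i(U,U';\cE)$. An element $g\in G(\mathbb{A}_f)$ maps it to $\bH^i(Ug^{-1},U'g^{-1};\cE)$. For a $K_p$-stable pair, (S1) gives $\HH^i=(\bH^i)^K$.

If two $K_p$-stable pairs satisfy $U_1g\subset U$ and $U_1'g\subset U'$, we thus obtain
\[
[KgK]:\HH^i(U,U';\cE)\to\HH^i(U_1,U_1';\cE),\qquad x\mapsto\sum_{\gamma\in KgK/K}(\gamma x)|_{U_1}.
\]
This is the usual pullback and trace along the Hecke correspondence. The formula shows that these maps commute with restrictions and connecting maps. It also shows that $T^\pm$ and the Hecke algebra away from $p$ act on the cohomology of any pair of $\pm$-traps.

\subsection{Acyclicity of the Hodge--Tate period map}
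Let $\cS^*_\infty$ be the inverse limit of the Berkovich spaces of the $\cS^*_{K^pK_p',F'}$, over all $K_p'$ and all finite extensions $F'\subset\Cp$ of $F$. It is a compact Hausdorff space.

\begin{lem}\label{lem-approx}
Let $x\in\cS^*_\infty$ and $\epsilon>0$. Let $\phi$ be a function on the preimage in $\cS_\infty$ of a neighborhood of $x$. There is a function $\psi$, defined near the image of $x$ in some $\cS^*_{K^pK_p',F'}$, such that $|\phi-\psi|<\epsilon$ above a neighborhood of $x$.
\end{lem}
\begin{proof}
Let $\mathcal{H}(x)$ be the completed union of the residue fields of the images of $x$, and $C$ its completed algebraic closure. By (S2), the fibre $Y_\infty$ of $\cS_\infty$ over this geometric point is a limit of connected proper $C$-varieties $Y$. For each of them $\HH^0(Y_{\text{\'et}},\ocal^+/p^n)$ is almost equal to $\ocal_C/p^n$, by the primitive comparison theorem in degree zero \cite[Theorem 3.17]{Sch2}. Taking the colimit over $Y$ and then the limit over $n$, we see that $\phi$ is a constant $c\in C$ on $Y_\infty$.

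This constant is fixed by the Galois group of $\mathcal{H}(x)$, so $c\in\mathcal{H}(x)$ by the theorem of Ax--Sen--Tate \cite{Ax}. Choose $\psi$ at finite level with $|\psi(x)-c|<\epsilon$. The condition $|\phi-\psi|<\epsilon$ is open on the Berkovich space of $\cS_\infty$, and it holds on the fibre over $x$. As that space is compact, it holds above a neighborhood of $x$.
\end{proof}

Let $L=\underline{V_{-2\rho_{nc}}}$ be the anticanonical bundle of $\FL$. It is ample, and $\pi^*L=\omega$. Call $R\subset\FL$ \emph{standard} if $R=\{|s_j|\leq|s_0|\text{ for all }j\}$ for finitely many global sections $s_j$ of some $L^k$, $k\geq1$, without common zero. Taking products of sections shows that the intersection of two standard sets is standard.

\begin{prop}\label{prop-acyclic}
If $R$ is standard, then $\bH^i(R;\cV_\kappa(-D))=0$ for $i>0$.
\end{prop}
\begin{proof}
Fix a continuous metric on $\omega^k$ over $\cS^*$. By compactness, $\max_j|\pi^*s_j|\geq\epsilon$ on $\cS_\infty$ for some $\epsilon>0$. By lemma \ref{lem-approx} and compactness, for every small enough $K'$ and large enough $F'$ there are a finite affinoid covering $\{O_a\}$ of $\cS^*_{K',F'}$ and sections $s_{a,j}\in\omega^k(O_a)$ with $|s_{a,j}-\pi^*s_j|\leq|p|\epsilon$ above $O_a$. They satisfy the hypotheses of lemma \ref{lem-fujita}, and the open set $O$ of that lemma has preimage $\cS_{K',F'}(R)$. By (S2),
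\[
\HH^i(\cS_{K'}(R),\cV_\kappa(-D))\otimes_FF'=\HH^i(O,f_*\cV_\kappa(-D))=0.\qedhere
\]
\end{proof}

\section{Overconvergent cohomologies and the spectral sequence}

We fix a sign and an element $t\in T^{\pm\pm}$. Slopes refer to $u_t$, and to $u_{t^{-1}}$ for the opposite sign.

\subsection{The finite slope part and analytic continuation}\label{ss-fs}

\begin{prop}\label{prop-fs}
Let $U'\subset U$ be $\pm$-traps. Then $\HH^i(U,U';\cE)$ has slope decompositions. Restriction to a smaller pair of traps of the same types is bijective on the parts of slope $\leq h$. If $U$ and $U'$ are quasi-compact, the projection to the part of slope $\leq h$ is induced by a continuous projection of the \v{C}ech complex onto a finite dimensional subcomplex.
\end{prop}
\begin{proof}
Let $(U_1,U_1')$ be a smaller pair of the same types. For $n\gg0$, lemma \ref{lem-attract} gives $Ut^n\subset U_1$ and $U't^n\subset U_1'$. So $[Kt^nK]$ maps $\HH^i(U_1,U_1';\cE)$ to $\HH^i(U,U';\cE)$, and its composites with restriction are $u_t^n$. Lemma \ref{lem-shift} therefore applies to the restriction map. Intersecting with the traps $A_I^\pm$, we are reduced to the case where $U$ and $U'$ are quasi-compact.

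In that case take $U_1=Ut^nK_p$ and $U_1'=U't^nK_p$. These are finite unions of translates of $Ut^n$ and $U't^n$. For $n\gg0$ their closures lie in $U$ and $U'$, again by lemma \ref{lem-attract}. Their preimages in $\cS$ are quasi-compact, since $\pi$ is. As $u_t^n$ factors through restriction to $(U_1,U_1')$, section \ref{ss-cech} represents it by a compact endomorphism of the \v{C}ech complex. The slope decompositions of that complex give the remaining assertions.
\end{proof}

For $s\in T^\pm$, the operator $u_s$ divides a power of $u_t$. So the finite slope part is the product of the generalized eigenspaces on which $T^\pm$ acts invertibly, and is independent of $t$. Taking intersections, we see that up to canonical Hecke equivariant isomorphism it depends only on the types of $U$ and $U'$.

\begin{proof}[Proof of theorem \ref{thm-main} (1) and (2)]
Slope decompositions exist by lemma \ref{lem-tubes} and proposition \ref{prop-fs}. Put $I_a=\{w:\ell_\pm(w)\leq a\}$. The filtration of $\cS$ by the open sets $\cS(\tube{I_a})$ gives a Hecke equivariant spectral sequence
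\[
\HH^{a+b}(\tube{I_a},\tube{I_{a-1}};\cE)\Rightarrow\HH^{a+b}(\cS,\cE).
\]
If $I$ and $I\setminus\{w\}$ are both $\pm$-closed, the set $Z_w=\tube{I}\setminus\tube{I\setminus\{w\}}$ does not depend on $I$. Indeed, it consists of the points which specialize into $C_w^+$ for the sign $-$, and of those whose rank one generization does so for the sign $+$. Thus $\tube{I_a}\setminus\tube{I_{a-1}}$ is the disjoint union of its closed subsets $Z_w$, $\ell_\pm(w)=a$. By excision the first page is $\bigoplus_w\HH_w^{a+b}(\cE)^\pm$. Taking parts of slope $\leq h$ proves (1).

By the same excision and proposition \ref{prop-fs}, \emph{every} pair of $\pm$-traps $U'\subset U$ whose types differ by the single element $w$ computes $\HH^i_w(\cE)^{\pm,fs}$. For such a pair, $U\setminus U'$ is a neighborhood of $wK_p$. The quasi-compact open sets $\cS(w\cG_sK_p)$ decrease to $\cS(wK_p)$, so they form a basis of its neighborhoods. Lemma \ref{lem-small} now proves (2).
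\end{proof}

\begin{rem}
The supports in the infinite diamond of \cite[\S\S5.3--5.4]{BP} are given by pairs of traps. The other supports allowed there are intermediate: their cohomology $V'$ sits in a factorization $V\xrightarrow{f}V'\xrightarrow{g}V_1$ of the restriction map between two pairs of traps of the same types. On $V'$ the operator $u_t^n$ is defined as $f\circ[Kt^nK]\circ g$. Lemma \ref{lem-shift}, applied to $f$ and $[Kt^nK]\circ g$, shows that $V'$ too has the same finite slope part.
\end{rem}

\subsection{Duality}
The Serre traces at the levels $K'\subset K$, divided by the degrees of $\cS_{K'}\to\cS$, glue to a linear form $\tr$ on $\bH^d(\FL;\Omega^d)$. It is $G(\mathbb{A}_f)$-invariant, since conjugate levels have the same degree by unimodularity.

Call two pairs $(U,U')$ and $(U_*,U_*')$ \emph{complementary} if $U\cup U_*'=U'\cup U_*=\FL$. The closed set $\FL\setminus(U'\cup U_*')$ then lies in $U\cap U_*$. The cup product of $x\in\bH^i(U,U';\cE)$ and $y\in\bH^{d-i}(U_*,U_*';\cE^*)$ is supported on this set, so it extends to $\FL$, and we put $\langle x,y\rangle=\tr(x\cup y)$. This pairing is invariant under translation, and under restriction to smaller complementary pairs.

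Suppose that the two pairs consist of traps of opposite signs, and that $x$ and $y$ are $K$-invariant. For $s\in T^\pm$, every term of $\langle u_sx,y\rangle$ and of $\langle x,u_{s^{-1}}y\rangle$ equals $\langle sx,y\rangle=\langle x,s^{-1}y\rangle$. The two sums have equally many terms, so $u_s$ is adjoint to $u_{s^{-1}}$. In particular, slope $\leq h$ is orthogonal to slope $>h$.

\begin{proof}[Proof of theorem \ref{thm-main} (3)]
By \eqref{eq-cover}, for $\pm$-closed sets $I'\subset I$ we obtain maps of finite dimensional spaces
\[
\beta_{I,I'}:\HH^{d-i}(U^\mp_{(I')^c},U^\mp_{I^c};\cE^*)^{\leq h}\to\bigl(\HH^i(U^\pm_I,U^\pm_{I'};\cE)^{\leq h}\bigr)^\vee.
\]
By the Leibniz rule for cup products, they commute up to sign with the long exact sequences of triples. We show that they are bijective.

The map $\beta_{\WM,\emptyset}$ is bijective by Serre duality on $\cS$. Next, $\beta_{I,\emptyset}$ is surjective. Indeed, by proposition \ref{prop-fs} an element of its target is induced by a continuous chain map on the \v{C}ech complex of $\cS(A_I^\pm)$. Lemma \ref{lem-dual} represents it by a class supported over $\overline{A_I^\pm}=\FL\setminus U^\mp_{I^c}$, and we take the component of slope $\leq h$ of that class. Exchanging the two signs and transposing, we find that $\beta_{\WM,I}$ is injective. Four consecutive maps between the long exact sequences for $\emptyset\subset I\subset\WM$ are
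\[
\beta_{\WM,\emptyset},\qquad\beta_{\WM,I},\qquad\beta_{I,\emptyset},\qquad\beta_{\WM,\emptyset}.
\]
By the four lemma $\beta_{I,\emptyset}$ is injective, hence bijective. The five lemma for $\emptyset\subset I'\subset I$ shows that every $\beta_{I,I'}$ is bijective.

The two spectral sequences are built from the long exact sequences of the chains $(I_a)$ and $(I_a^c)$, and $I_a^c=\{w:\ell_\mp(w)\leq d-a-1\}$. So the $\beta_{I_a,I_{a'}}$ put their terms $\mathbf{E}_r^{a,b}$ and $\mathbf{E}_r^{d-a,-b}$ in perfect duality, compatibly with Serre duality on the abutments.

It remains to see that on the first page the summands indexed by $w\neq w'$ are orthogonal. Their classes come from cohomology relative to $U^\pm_{I_a\setminus\{w\}}$ and to $U^\mp_{I_{a-1}^c\setminus\{w'\}}$ respectively. These two sets cover $\FL$ by \eqref{eq-cover}, so the cup product has empty support.
\end{proof}

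\subsection{Cohomological vanishing}
\begin{proof}[Proof of theorem \ref{thm-main} (4)]
By duality it is enough to treat $\cE=\cV_\kappa(-D)$, for both signs. By proposition \ref{prop-acyclic}, a union of $n$ standard sets has $\bH^i=0$ for $i\geq n$. Below, the $x_i$ denote sections generating a power $L^k$ over $\ocal_F$.

Take the sign $+$. Let $I$ be $+$-closed and nonempty, and put $e=\dim X_I^+$. For suitable $k$, there are integral sections $f_l$ of $L^k$ which cut out $X_I^+$, and integral sections $h_0,\dots,h_e$ with no common zero on the special fibre of $X_I^+$. The union of the $e+1$ standard sets
\[
R_j=\{|x_i|\leq|h_j|\text{ and }|f_l|\leq|ph_j|\text{ for all }i,l\}
\]
lies between $A_I^+$ and $\tube{I}$. So the restriction map $\HH^i(\tube{I};\cE)\to\HH^i(A_I^+;\cE)$ is zero for $i>e$. It is bijective on finite slope parts, which therefore vanish. Apply this to $I_w$ and to $I_w\setminus\{w\}$, for which $e\leq\ell(w)$ and $e\leq\ell(w)-1$, and use the long exact sequence of the pair.

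Take the sign $-$, and let $N^-$ be opposite to $N$. In the special fibre, $C_w^+$ is a coordinate subspace of codimension $\ell_-(w)$ in the affine space $Q=P\backslash PN^-w$. By excision, $\bH^i(\tube{I_w},\tube{I_w\setminus\{w\}};\cE)$ is the relative cohomology of the tubes of $Q$ and $Q\setminus C_w^+$. Now $Q$, and each of its principal open subsets, is the non-vanishing locus of an integral section $h$ of some $L^k$. Its tube $\{|x_i|\leq|h|\text{ for all }i\}$ is standard. So the first tube is standard and the second is a union of $\ell_-(w)$ standard sets. The relative cohomology thus vanishes for $i>\ell_-(w)$.
\end{proof}

This completes the proof of theorem \ref{thm-main}.

\subsection{Lower bounds on slopes}
Fix $w\in\WM$. As $w^{-1}$ takes the positive roots of $M$ into $\Phi^+$, we have $\chi_w^\pm=\sigma+\delta$, where
\[
\sigma=\begin{cases}w^{-1}w_{0,M}\kappa&\text{for }+,\\ w^{-1}\kappa&\text{for }-,\end{cases}
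\qquad\delta=\sum_{\alpha\in\Phi^\pm\cap w^{-1}\Phi_N}\alpha.
\]
The term $\sigma$ will come from the vector bundle, as in \cite[\S5.9]{BP}. The term $\delta$ will come from differential forms.

Choose a lattice in $V_\kappa$ stable under the integral model of $M$. A section $\phi$ of $\underline{V_\kappa}$ has the norm $\|\phi\|=|\phi(g)|$ at a rank one point $Pg$ with $g$ integral. By (S3) this defines a $K_p$-invariant norm on $\cV_\kappa$ over $\cS_\infty$. The lattice dual to $\det\mathfrak{n}_{\ocal_F}$ gives a norm on $\omega$ in the same way, and hence we have one on $\mathcal{W}=\cV_\kappa\otimes\omega^{-1}$.

Let $\cK\supset K_p$ be the affinoid group of integral elements which lie in $B$ modulo $p$. Put $\gamma=t^n$. Let $\mathcal{Y}$ be a smooth projective toroidal compactification at level $K\cap\gamma K\gamma^{-1}$, fine enough that the projection $p_1$ and the translation $p_2$ by $\gamma$ extend to maps $\mathcal{Y}\to\cS$. Put $\Theta=p_1^{-1}\cS(w\cK)\cap p_2^{-1}\cS(w\cK)$.

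\begin{lem}\label{lem-estimates}
\begin{enumerate}
\item Over $\Theta$, the map $p_2^*\cV_\kappa\to p_1^*\cV_\kappa$ has norm at most $|\sigma(\gamma)|$.
\item Let $\mathrm{Spf}\,R$ be \'etale over the formal torus $\mathrm{Spf}\,\ocal_{\Cp}\langle z_1^{\pm1},\dots,z_d^{\pm1}\rangle$, with generic fibre an open subset $O$ of $\Theta_{\Cp}$ which avoids the boundary. Let $\eta\in\Omega^d(O)$ satisfy $\|\eta\|<|\delta(\gamma)|^{-1}$ everywhere, as a section of $p_1^*\omega$. Then $p\,d!\,\eta\in\Omega^d_R$.
\end{enumerate}
\end{lem}
\begin{proof}
The group $w\cK w^{-1}$ is the product of its intersections with $N$, $M$ and $N^-$, because this holds for $wBw^{-1}$ modulo $p$. Such factorizations are unique and are preserved by $T$-conjugation. So, with $\cK_\gamma=\cK\cap\gamma\cK\gamma^{-1}$, the group $\mathcal{J}=w\cK_\gamma w^{-1}$ factors in the same way. Since $N^-$ embeds in $\FL$, it also follows that $w\cK\cap w\cK\gamma^{-1}=w\cK_\gamma$ in $\FL$. Thus $\Theta$ is the preimage of $w\cK_\gamma$.

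For $g\in\cK_\gamma$ and a section $\phi$ of $\underline{V_\kappa}$, we have
\[
(\gamma\phi)(wg)=\phi(wg\gamma)=(w\gamma w^{-1})\,\phi(w\gamma^{-1}g\gamma).
\]
Both $wg$ and $w\gamma^{-1}g\gamma$ are integral. The norm of $w\gamma w^{-1}$ on $V_\kappa$ is attained on the lowest weight for $+$ and on the highest weight for $-$, so it equals $|\sigma(\gamma)|$. This proves (1).

As $N$ is abelian, $\mathcal{J}\cap N=\exp\mathfrak{n}_\gamma$ for a lattice $\mathfrak{n}_\gamma\subset\mathfrak{n}$. Looking at each root group gives $\det\mathfrak{n}_\gamma\subset\delta(\gamma)\det\mathfrak{n}_{\ocal_F}$. Now $M$ fixes $d\mu$, and $\mathrm{Ad}(\exp x)d\mu=d\mu-x$ for $x\in\mathfrak{n}$. So the lattice $\mathfrak{n}_\gamma\oplus\ocal_F\,d\mu$ in \eqref{eq-ext} is stable under $\mathcal{J}\cap P$. It defines a $\cK_\gamma$-equivariant extension of $\ocal^+$-modules on the orbit $w\cK_\gamma$. Since $K_p\cap\gamma K_p\gamma^{-1}\subset\cK_\gamma$, the pullback of this extension descends to the pro-\'etale site of $O$. Hence $\xi|_O$ lifts to a class with coefficients in the $\widehat\ocal^+$-lattice of $\mathcal{T}\otimes\widehat\ocal$ given by $\mathfrak{n}_\gamma$.

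By hypothesis, $\eta$ maps the determinant of this lattice into $\widehat\ocal^+$. So $\eta(\xi^d)$ comes from $\HH^d_{\text{pro\'et}}(O,\widehat\ocal^+)$. By (S4), its image in $\HH^d_{\text{pro\'et}}(O,\widehat\ocal)=\Omega^d(O)$ is $\pm d!\,\eta$. Finally, the usual computation with the perfectoid torus \cite[Lemmas 5.5 and 5.6]{Sch1} shows that $\HH^d_{\text{pro\'et}}(O,\widehat\ocal^+)$, modulo torsion, is almost generated over $R$ by the product of the Kummer classes of the $z_i$. Its image therefore lies in $p^{-1}\Omega^d_R$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm-slopes}]
As $\kappa^\vee+\rho=-w_{0,M}(\kappa+\rho)$, duality exchanges the bounds for $(\cE,\pm)$ and $(\cE^*,\mp)$. So we may assume that $\cE=\cV_\kappa(-D)=\mathcal{W}\otimes\Omega^d$. It is enough to treat $t\in T^{\pm\pm}$: for $s\in T^\pm$, apply the result to $s^jt$ and let $j\to\infty$. By lemma \ref{lem-small} we may work with $H=\HH^i(A,A';\cE)^{\leq h}$, where $A'\subset A$ are quasi-compact traps and $A\setminus A'\subset w\cK$. We will bound $u_t^n$ on $H$, up to a constant independent of $n$.

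\emph{A lattice.} Fix a flat projective $\ocal_F$-model $\mathbf{S}$ of $\cS$ on which $\cS(A)$, $\cS(A')$ and $\cS(w\cK)$ are tubes of open sets, and on which $\mathcal{W}$ and $\Omega^d$ extend to vector bundles $\mathbf{W}$ and $\mathbf{O}$. Normalize the relative dualizing complex $\omega^\bullet_{\mathbf{S}}$ so that its generic fibre is $\Omega^d$ in degree $0$. After rescaling $\mathbf{O}$ by a power of $p$, the identity of $\Omega^d$ extends to a map $\omega^\bullet_{\mathbf{S}}\to\mathbf{O}$. Let $\Lambda\subset H$ be the image of the relative cohomology of the formal completion of $\mathbf{W}\otimes\mathbf{O}$. It spans $H$, and it is bounded by the last assertion of proposition \ref{prop-fs}. So it is a lattice.

\emph{The correspondence.} Write $p_j^{-1}A$ for $p_j^{-1}\cS(A)$. The operator $u_t^n$ is the composite of three maps:
\begin{itemize}
\item pullback by $p_2$ to the cohomology of $p_1^{-1}A$ with support in $Z=p_1^{-1}A\setminus p_2^{-1}A'$;
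\item the map induced by $\varphi:p_2^*\cE\to p_1^*\mathcal{W}\otimes\Omega^d_{\mathcal{Y}}$;
\item enlargement of the support to $p_1^{-1}(A\setminus A')$, followed by the trace of differential forms along $p_1$.
\end{itemize}
If $x\in A$ and $x\gamma\notin A'$, then both $x$ and $x\gamma$ lie in $A\setminus A'$. Hence $Z\subset\Theta$, and by excision only the restriction of $\varphi$ to $\Theta$ matters.

By the reduced fibre theorem \cite{BLR}, over some finite extension $F'$ of $F$ the variety $\mathcal{Y}$ has a normal projective model $\mathbf{Y}$, with geometrically reduced special fibre, to which $p_1$ and $p_2$ extend. Its canonical sheaf $\omega_{\mathbf{Y}}$ is the lowest cohomology sheaf of $\omega^\bullet_{\mathbf{Y}}$. It is reflexive, and equals $\Omega^d$ on the smooth locus. Grothendieck duality extends the trace to
\[
\mathrm{R}p_{1*}\omega_{\mathbf{Y}}\to\mathrm{R}p_{1*}\omega^\bullet_{\mathbf{Y}}\to\omega^\bullet_{\mathbf{S}}\otimes\ocal_{F'}\to\mathbf{O}\otimes\ocal_{F'}.
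\]
Specialization is surjective, so the inclusions between the above sets also hold in the special fibre. Thus the first and third maps exist on the formal completions of the models.

\emph{The estimate.} We claim that there is an integer $c$, independent of $n$, such that over the formal open set with tube $\Theta$,
\begin{equation}\label{eq-claim}
\varphi\bigl(p_2^*(\mathbf{W}\otimes\mathbf{O})\bigr)\subset p^{-c}\chi_w^\pm(\gamma)\,p_1^*\mathbf{W}\otimes\omega_{\mathbf{Y}}.
\end{equation}
As $\omega_{\mathbf{Y}}$ is reflexive, this can be checked over $\ocal_{\Cp}$ near the generic points of the special fibre. These lie in the smooth locus and outside the closure of the boundary. So they have neighborhoods $\mathrm{Spf}\,R$ as in lemma \ref{lem-estimates} (2), on which the bundles are free.

Let $e$ be a section of $p_2^*(\mathbf{W}\otimes\mathbf{O})$ over $R$, and write $\varphi(e)=\sum e_j\otimes\eta_j$ in a basis $(e_j)$ of $p_1^*\mathbf{W}$. As $\cS_\infty$ is quasi-compact, local sections of $\mathbf{W}\otimes\mathbf{O}$ have bounded norm in $\cV_\kappa$, and the norm on $\mathcal{W}$ is equivalent to the one defined by $\mathbf{W}$. These are statements about $\mathbf{S}$ alone. So lemma \ref{lem-estimates} (1) gives $\|\eta_j\|\leq c_1|\sigma(\gamma)|$, with $c_1$ independent of $n$. Lemma \ref{lem-estimates} (2) now gives \eqref{eq-claim}.

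It follows that $u_t^n\Lambda\subset p^{-c}\chi_w^\pm(t)^n\Lambda\otimes\ocal_{F'}$. An eigenvalue $\lambda(t)$ of $u_t$ on $H$ therefore satisfies $nv(\lambda(t))\geq nv(\chi_w^\pm(t))-c$. Let $n\to\infty$.
\end{proof}

\subsection{Small slopes and classicality}
\begin{proof}[Proof of corollary \ref{cor-class}]
By theorem \ref{thm-slopes}, $\HH^i_w(\cE)^{\pm,ss}=0$ for $w\notin C(\kappa)^\pm$. So only the $w\in C(\kappa)^\pm$ contribute to the small slope part of the spectral sequence. If there is a single such $w$, this gives the isomorphism. In general, theorem \ref{thm-main} (4) gives the stated ranges of vanishing.
\end{proof}

\begin{thebibliography}{DLLZ}
\bibitem[Ax]{Ax} J. Ax, \emph{Zeros of polynomials over local fields---the Galois action}, J. Algebra 15 (1970).
\bibitem[Bey]{Bey} P. Beyer, \emph{On Serre-duality for coherent sheaves on rigid-analytic spaces}, Manuscripta Math. 93 (1997).
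\bibitem[BL]{BL} S. Bosch and W. L\"utkebohmert, \emph{Formal and rigid geometry I}, Math. Ann. 295 (1993).
\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{Formal and rigid geometry IV. The reduced fibre theorem}, Invent. Math. 119 (1995).
\bibitem[BP]{BP} G. Boxer and V. Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.
\bibitem[BP2]{BP2} G. Boxer and V. Pilloni, \emph{Higher Hida theory for Siegel modular forms}, 2023.
\bibitem[Buz]{Buz} K. Buzzard, \emph{Analytic continuation of overconvergent eigenforms}, J. Amer. Math. Soc. 16 (2003).
\bibitem[CS]{CS} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
\bibitem[Col]{Col} R. Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. 124 (1996).
\bibitem[Con]{Con} C. Conley, \emph{Isolated invariant sets and the Morse index}, CBMS Regional Conference Series 38, 1978.
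\bibitem[DLLZ]{DLLZ} H. Diao, K.-W. Lan, R. Liu and X. Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).
\bibitem[FP]{FP} N. Fakhruddin and V. Pilloni, \emph{Hecke operators and the coherent cohomology of Shimura varieties}, arXiv:1910.03790.
\bibitem[FR]{FR} J. Franks and D. Richeson, \emph{Shift equivalence and the Conley index}, Trans. Amer. Math. Soc. 352 (2000).
\bibitem[Fuj]{Fuj} T. Fujita, \emph{Vanishing theorems for semipositive line bundles}, Lecture Notes in Math. 1016, 1983.
\bibitem[GK]{GK} E. Grosse-Kl\"onne, \emph{Rigid analytic spaces with overconvergent structure sheaf}, J. reine angew. Math. 519 (2000).
\bibitem[Har]{Har} M. Harris, \emph{Automorphic forms of $\bar\partial$-cohomology type as coherent cohomology classes}, J. Differential Geom. 32 (1990).
\bibitem[How]{How} S. Howe, \emph{Slope classicality via completed cohomology}, arXiv:2111.15576.
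\bibitem[Kem]{Kem} G. Kempf, \emph{The Grothendieck--Cousin complex of an induced representation}, Adv. Math. 29 (1978).
\bibitem[Kie]{Kie} R. Kiehl, \emph{Der Endlichkeitssatz f\"ur eigentliche Abbildungen in der nichtarchimedischen Funktionentheorie}, Invent. Math. 2 (1967).
\bibitem[Lan]{Lan} K.-W. Lan, \emph{Vanishing theorems for coherent automorphic cohomology}, Res. Math. Sci. 3 (2016).
\bibitem[LP]{LP} K.-W. Lan and L. Pan, \emph{Some vanishing results for the rational completed cohomology of Shimura varieties}, arXiv:2603.27932.
\bibitem[Mum]{Mum} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).
\bibitem[Nat]{Nath} A. Nath, \emph{Canonical subgroups and perfectoid Shimura varieties}, arXiv:2612.42188.
\bibitem[Pan]{Pan} L. Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi 10 (2022).
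\bibitem[Par]{Par} A. Partofard, \emph{Perfectoidness of proper Shimura varieties with limpid integral models}, arXiv:2609.33808.
\bibitem[PS]{PS} V. Pilloni and B. Stroh, \emph{Cohomologie coh\'erente et repr\'esentations galoisiennes}, Ann. Math. Qu\'e. 40 (2016).
\bibitem[RC]{RC} J. E. Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.
\bibitem[Sch1]{Sch1} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).
\bibitem[Sch2]{Sch2} P. Scholze, \emph{Perfectoid spaces: a survey}, Current Developments in Mathematics 2012.
\bibitem[Sch3]{Sch3} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem[Ser]{Ser} J.-P. Serre, \emph{Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques}, Publ. Math. IH\'ES 12 (1962).
\bibitem[Wit]{Wit} J. Witaszek, \emph{Relative semiampleness in mixed characteristic}, Duke Math. J. 173 (2024).
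\end{thebibliography}

\end{document}
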